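\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\def\bu{\mathbf{u}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\cR{\mathcal{R}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Backflow in an infinitely long nozzle]{Backflow of steady Navier--Stokes flows in an infinitely long nozzle at large Reynolds number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Steady Euler flows that enter a two-dimensional nozzle with the Poiseuille profile can move forward everywhere, at the price of a stagnation region. We show that slightly viscous flows cannot. In every smooth nozzle with flat ends, except the straight strip, every bounded steady Navier--Stokes flow with the no-slip condition runs backwards somewhere once the Reynolds number is large enough. No symmetry, smallness, asymptotic expansion or bound uniform in the viscosity is assumed, and contracting nozzles are included.

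First, we prove estimates independent of the viscosity for flows with nonnegative horizontal velocity. Second, we show that their vorticity obeys the inviscid law outside a layer of vanishing flux, and we bound it from below inside this layer. Finally, a Harnack inequality shows that an inviscid limit of such flows has no stagnation region, which forces the nozzle to be a strip.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background}
A viscous fluid driven fast enough through a channel of variable shape does not follow the walls. It detaches, and part of it moves against the stream. Since Prandtl, this has been explained by means of the boundary layer equations. The purpose of this paper is to derive the reversal of the flow from the Navier--Stokes system itself.

By a \emph{nozzle} we mean a domain
\[
\Omega=\{(x,y):h_0(x)<y<h_1(x),\ x\in\mathbb R\},
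\]
where $h_0<h_1$ are smooth and, for some $\ell>0$ and $a<b$,
\[
(h_0,h_1)=(0,1)\ \text{ for }x\le0,\qquad (h_0,h_1)=(a,b)\ \text{ for }x\ge\ell .
\]
The velocity $\bu=(u_1,u_2)$ and the pressure $p$ of a steady flow with viscosity $\nu>0$ satisfy
\begin{equation}\label{NS}
(\bu\cdot\nabla)\bu+\nabla p=\nu\Delta\bu,\qquad \Div\bu=0\qquad\text{in }\Omega .
\end{equation}
We impose the no-slip condition and prescribe the flux:
\begin{equation}\label{BC}
\bu=0\ \text{ on }\partial\Omega,\qquad \int_{h_0(x)}^{h_1(x)}u_1(x,y)\,dy=Q>0 .
\end{equation}
The Reynolds number is $Q/\nu$. Ladyzhenskaya and Solonnikov \cite{LS} proved that this problem has a bounded solution at every Reynolds number. In the strip $\mathbb R\times(0,1)$, one solution is the Poiseuille flow $(6Qy(1-y),0)$.

The inviscid problem with the Poiseuille flow as upstream state was solved by Li, L\"u, Shahgholian and Xie \cite{LLSX}. For $0\le a<b\le1$ they constructed a Lipschitz Euler flow which has $u_1>0$ between two $C^1$ graphs and is at rest elsewhere. They also showed that the stagnation region is nonempty in certain nozzles that are somewhere wider than the inlet. All these flows satisfy
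\begin{equation}\label{forward}
u_1\ge0\quad\text{in }\Omega .
\end{equation}
A sign condition of this kind underlies much of the theory of nozzle flows, and also the classical theory of steady boundary layers. It is therefore natural to ask in which nozzles \eqref{forward} survives a small viscosity.

\subsection{Main results}
The answer is that it survives only in the strip.

\begin{theorem}\label{main}
Let $\Omega$ be a nozzle other than $\mathbb R\times(0,1)$. There is a number $R_*=R_*(\Omega)$ with the following property. If $Q/\nu>R_*$, then every solution $\bu\in C^2(\overline\Omega)\cap L^\infty(\Omega)$ of \eqref{NS}--\eqref{BC} satisfies $u_1<0$ on a nonempty open subset of $\Omega$.
\end{theorem}

\begin{remark}
The bound on $\bu$ may depend on the solution in any way, and no limit is prescribed at either end. Thus the theorem covers the solutions of \cite{LS}, as well as all solutions that converge to Poiseuille flows at infinity.
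\end{remark}

\begin{remark}
The nozzle may be arbitrarily close to the strip, and it may be a monotone contraction. The latter case agrees with the formal analysis of Smith \cite{Smith1,Smith2}, who predicted separation upstream of a constriction.
\end{remark}

\begin{remark}
Neither hypothesis can be dropped. In the strip the Poiseuille flow satisfies \eqref{forward} at every Reynolds number. If $Q/\nu$ is small and $\Omega$ is close to the strip, the solution of \cite{Amick} is a $C^1$-small perturbation of the Poiseuille flow and satisfies \eqref{forward} too.
\end{remark}

\begin{remark}
The last part of the proof uses compactness, so $R_*$ is not explicit. We do not determine the position or the size of the reversed flow, and we do not prove that it contains a closed streamline.
\end{remark}

\subsection{Related results}
For the steady Prandtl equation with a prescribed adverse pressure gradient, separation was analysed formally by Goldstein \cite{Goldstein}, and rigorously by Dalibard and Masmoudi \cite{DM} and by Shen, Wang and Zhang \cite{SWZ}. These results do not transfer to \eqref{NS}, where the pressure is unknown and the boundary layer approximation has not been justified near separation. For the full system, reversed flow is known in special configurations, such as the Jeffery--Hamel flows, Fraenkel's flows in channels with slightly curved walls \cite{Fraenkel}, and Moffatt's corner eddies \cite{Moffatt}. We know of no earlier theorem that yields backflow for all solutions in a general smooth nozzle.

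For the Euler system, Hamel and Nadirashvili \cite{HN} proved that flows in a strip whose speed is bounded away from zero are shear flows. Gui, Xie and Xu classified flows with stagnation points \cite{GXX1} and studied vanishing viscosity limits in bounded domains and in the flat strip \cite{GXX2}.

Whether \eqref{NS}--\eqref{BC} has a solution converging to Poiseuille flows is Leray's problem; see \cite{Amick,LS,Galdi}. Recent progress at arbitrary flux concerns straight domains. Local uniqueness in a channel is proved in \cite{GGKRS}. Sha, Wang and Xie \cite{SWX} showed that a bounded axisymmetric flow in a circular pipe with nonnegative axial velocity is the Hagen--Poiseuille flow. The upstream convergence in Corollary \ref{cor} below is a planar statement of the same type, and we claim no novelty for it. What we need are estimates that are uniform in $\nu$ and pass through the curved part of the nozzle.

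\subsection{Key ideas of proofs}
Suppose that \eqref{forward} holds along a sequence $\nu\to0$, with $Q=1$. Let $\psi$ be the stream function and $\omega=\Delta\psi$.

The first difficulty is that no bound uniform in $\nu$ is given. We test the vorticity equation with the difference between the height that a streamline has in the Poiseuille flow and its actual relative height. The viscous term is then coercive, by an identity of the kind used in entropy estimates for the thin film equation \cite{BF,DGG}. The inertial term is coercive because of \eqref{forward}. This gives a uniform H\"older bound for $\psi$.

The H\"older bound makes the enstrophy inequality subcritical. Together with an argument on level curves of the vorticity, in the tradition of \cite{GW,Amick2}, it gives $\omega=f(\psi)+o(1)$ pointwise where $\delta\le\psi\le1-\delta$. Here $f$ is the nonlinearity found in \cite{LLSX}, and $\delta\to0$.

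The central observation concerns the remaining layer. By \eqref{forward} the wall vorticity has a sign, and the maximum principle gives essentially $\Delta\psi\ge\psi/\delta$ where $\psi\le\delta$. Inside a stagnation region of the limit this forces $\psi\le\nu$. There the vorticity equation is \emph{uniformly} elliptic. The weak Harnack inequality then carries so much vorticity into the region that $\psi$ cannot be this small.

Hence the limit is an Euler flow without stagnation region. A gradient bound opposite to that of Modica \cite{Modica} shows that such a flow exists only in the strip.

\subsection{Organization of the paper}
Section \ref{secstream} sets up the equations for the stream function. Section \ref{secest} contains the uniform estimates, and Section \ref{secvort} the pointwise analysis of the vorticity. In Section \ref{seclimit} we pass to the limit and prove Theorem \ref{main}.

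\subsection{Notation}
Dividing $\bu$ and $\nu$ by $Q$, we assume that $Q=1$ and $\nu<1$. A \emph{forward flow} is a solution $\bu\in C^2(\overline\Omega)\cap L^\infty(\Omega)$ of \eqref{NS}--\eqref{forward}. Unless stated otherwise, the positive constants $c,C,C_0,N$ depend only on $\Omega$, and so does the meaning of ``$\nu$ small''.

\medskip
\begin{tabular}{ll}
$\Gamma_i$ & the wall $\{y=h_i(x)\}$, $i=0,1$\\[2pt]
$w$, $s$ & the width $h_1-h_0$ and the relative height $(y-h_0)/w$\\[2pt]
$\Omega_X$ & $\Omega\cap\{X<x<X+1\}$\\[2pt]
$\bar\psi$, $U$ & $\bar\psi(\eta)=3\eta^2-2\eta^3$ and $U(\eta)=\bar\psi'(\eta)=6\eta(1-\eta)$\\[2pt]
$\kappa$, $f$ & the inverse of $\bar\psi:[0,1]\to[0,1]$, and $f=U'\circ\kappa=6-12\kappa$\\[2pt]
$L$, $\delta$ & $L=\nu^{-2/3}$ and $\delta=|\log\nu|^{-4}$
\end{tabular}
\medskip

The function $f$ is decreasing, belongs to $C^{1/2}([0,1])$, and is analytic in $(0,1)$. Since $\bar\psi(1/3)>1/4$, we have $f>2$ on $[0,1/4]$.

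\section{Stream function formulation}\label{secstream}

Let $\bu$ be a forward flow. The local regularity theory for the Stokes system (\cite[Chapter IV]{Galdi}, \cite{Kang}) gives, for $k\ge0$ and $1<q<\infty$,
\begin{equation}\label{stokes}
\|\bu\|_{W^{k+1,q}(\Omega_X)}\le C_{k,q}\big(\nu^{-1}\|\bu\otimes\bu\|_{W^{k,q}(\Omega_X')}+\|\bu\|_{L^q(\Omega_X')}\big),
\end{equation}
where $\Omega_X'=\Omega\cap\{X-1<x<X+2\}$. Hence all derivatives of $\bu$ are bounded in $\overline\Omega$. Like every smooth solution of \eqref{NS}, $\bu$ is real analytic in $\Omega$.

Write $\bu=(\psi_y,-\psi_x)$ and $\omega=\Delta\psi$. Then
\begin{equation}\label{vort}
\bu\cdot\nabla\omega=\nu\Delta\omega\ \text{ in }\Omega,\qquad \psi=i,\quad\nabla\psi=0\ \text{ on }\Gamma_i .
\end{equation}
We extend $\psi$ by $0$ below $\Gamma_0$ and by $1$ above $\Gamma_1$. The substitution $(y,\psi)\mapsto(1-y,1-\psi)$ preserves the class of problems considered and exchanges the walls. Put
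\[
\eta=\kappa(\psi),\qquad \Xi=\omega-f(\psi),\qquad \sigma=u_1^2-u_2^2,\qquad\tau=-u_1u_2 .
\]
From now on $U$ and $U'$ are evaluated at $\eta$. Differentiation gives
\begin{equation}\label{chain}
\nabla\psi=U\nabla\eta,\qquad D^2\psi=UD^2\eta+U'\,\nabla\eta\otimes\nabla\eta,
\end{equation}
and
\begin{equation}\label{stress}
\omega u_1=\tau_x+\tfrac12\sigma_y,\qquad \omega u_2=\tfrac12\sigma_x-\tau_y .
\end{equation}
Since $\sigma=\tau=0$ on the walls, every $\phi\in C_c^\infty(\overline\Omega)$ satisfies
\begin{equation}\label{weak}
-\int_\Omega\omega\,\bu\cdot\nabla\phi=\int_\Omega\tau(\phi_{xx}-\phi_{yy})+\sigma\phi_{xy}.
\end{equation}

\begin{lemma}\label{basic}
The map $(x,y)\mapsto(x,\psi)$ is a homeomorphism of $\Omega$ onto $\mathbb R\times(0,1)$. We have $\omega\ge0$ on $\Gamma_0$ and $\omega\le0$ on $\Gamma_1$. Moreover, $\eta$ is Lipschitz continuous, with a constant that depends on the flow.
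\end{lemma}

\begin{proof}
On each vertical section, $\psi$ is analytic, nondecreasing and nonconstant, hence strictly increasing. On the walls $\omega$ is the second normal derivative of $\psi$, which gives its sign. The extended $\psi$ has bounded second derivatives and takes values in $[0,1]$. By Taylor's formula, $|\nabla\psi|^2$ is at most a constant times $\min(\psi,1-\psi)$. The latter is comparable to $U^2$, so $\nabla\eta$ is bounded.
\end{proof}

The next lemma expresses that information does not travel far against a forward flow.

\begin{lemma}\label{decay}
Let $X'\ge X+1$. Let $V\ge0$ be Lipschitz in $\Omega\cap\{x<X'\}$, and let it vanish on the walls and for all sufficiently negative $x$. Suppose that in $\{V>0\}$ it is smooth and satisfies $\nu\Delta V-\bu\cdot\nabla V\ge-\nu g$. Then
\[
\int_{\Omega\cap\{x<X\}}V^2\le C\int_{\Omega\cap\{x<X'\}}g^2+Ce^{-c(X'-X)}\sup V^2 .
\]
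\end{lemma}

\begin{proof}
Let $m(x)=e^{-\beta(x-X)_+}\min(1,X'-x)$ with $\beta>0$. Multiply the inequality by $m^2(V-\eps)_+$, integrate, and let $\eps\to0$. This gives
\[
\int|\nabla(mV)|^2\le\int (m')^2V^2+\int m^2gV+\frac1\nu\int mm'u_1V^2 .
\]
The last term is nonpositive, and $|m'|\le\beta m$ for $x<X'-1$. For a small $\beta=\beta(\Omega)$, the claim follows from the Poincar\'e inequality on vertical sections.
\end{proof}

\section{Uniform estimates for forward flows}\label{secest}

Let $\mathbf e_1,\mathbf e_2$ be the coordinate vectors. We measure the distance from the Poiseuille flow of the local width by the two nonnegative quantities
\begin{align*}
\cK(x)&=\int_{h_0}^{h_1}\Big(\frac12\eta_y\Big|\bu-\frac Uw\mathbf e_1\Big|^2+\frac{u_2^2}{w}\Big)dy,\\
\cD(x)&=\int_{h_0}^{h_1}\Big(U|D^2\eta|^2+\Big|\nabla\eta-\frac{\mathbf e_2}w\Big|^2+\Big|\nabla\eta-\frac{\mathbf e_2}w\Big|^4\Big)dy .
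\end{align*}
Since $0\le u_1=U\eta_y\le\frac32\eta_y$ and $\int u_1\,dy=\int\eta_y\,dy=1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{Kbounds}
\int (u_1^3+u_1^2+u_2^2)\,dy\le C(1+\cK),\qquad\int|\tau|\,dy\le C\cK^{1/2}.
\end{equation}

\subsection{The basic inequality}

\begin{lemma}\label{master}
The function $\cD$ is locally integrable. There is $C_0\ge1$ such that, for all $0\le\chi\in C_c^\infty(\mathbb R)$,
\begin{equation}\label{masterineq}
\begin{aligned}
c\nu\int_{\mathbb R}\chi\cD-\int_{\mathbb R}\chi'\cK\le{}&C\int_{\mathbb R}|\chi''|\cK^{1/2}+C\nu\int_{\mathbb R}(|\chi'|+|\chi''|)(1+\cD^{3/4})\\
&+C_0\int_0^\ell\Big(\chi\cK+(\chi+|\chi'|)(1+\cK^{1/2})\Big).
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We test \eqref{vort} with a regularization of $\chi(\eta-s)$.

\emph{Step 1. The test function.} For small $\eps>0$ set
\[
\eta_\eps=\kappa\big(\bar\psi(\eps)+(1-2\bar\psi(\eps))\psi\big),\qquad \phi_\eps=\chi(x)\big(\eta_\eps-\eps-(1-2\eps)s\big).
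\]
Both are smooth in $\overline\Omega$, and $\phi_\eps=0$, $\nabla\eta_\eps=0$ on the walls. Since $U(\eta_\eps)\ge U(\eta)$, Lemma \ref{basic} and the analogue of \eqref{chain} show that $\nabla\eta_\eps$ and $U(\eta_\eps)D^2\eta_\eps$ are bounded independently of $\eps$. Hence dominated convergence applies to all integrals below, except for those quadratic in $D^2\eta_\eps$. By \eqref{vort},
\begin{equation}\label{tested}
\nu\int_\Omega\phi_\eps\Delta\omega=-\int_\Omega\omega\,\bu\cdot\nabla\phi_\eps .
\end{equation}

\emph{Step 2. The inertial term.} We have $\bu\cdot\nabla\eta_\eps=0$ and $\tau\,\partial_x\eta_\eps=u_2^2\,\partial_y\eta_\eps$. So \eqref{stress} gives
\[
-\int_\Omega\omega\,\bu\cdot\nabla(\chi\eta_\eps)=-\int_\Omega\chi'\eta_\eps\,\omega u_1=\int_\Omega\chi''\eta_\eps\tau+\frac12\chi'|\bu|^2\partial_y\eta_\eps .
\]
For the rest of $\phi_\eps$ we use \eqref{weak}. As $\eps\to0$, the right side of \eqref{tested} tends to
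\[
\int_\Omega\chi'\Big(\frac12\eta_y|\bu|^2-\frac\sigma w\Big)+\chi''(\eta-s)\tau-(2\chi's_x+\chi s_{xx})\tau+\chi\frac{w'}{w^2}\sigma .
\]
Because $u_1=U\eta_y$ and $\int_0^1U(\eta)^2d\eta=6/5$,
\[
\int_{h_0}^{h_1}\Big(\frac12\eta_y|\bu|^2-\frac\sigma w\Big)dy=\cK-\frac3{5w^2}.
\]
Integrate $\chi'w^{-2}$ by parts, and recall that $w'$ and $s_x$ vanish for $x\notin[0,\ell]$. By \eqref{Kbounds}, the limit is at most $\int\chi'\cK$ plus the first and third terms on the right of \eqref{masterineq}.

\emph{Step 3. The viscous term.} Write $|\omega|=6\alpha^2$ on $\partial\Omega$, with $\alpha\ge0$. Green's formula and the signs in Lemma \ref{basic} give
\[
\int_\Omega\phi_\eps\Delta\omega=\int_\Omega\omega\Delta\phi_\eps-6(1-2\eps)\int_{\partial\Omega}\chi\alpha^2|\nabla s| .
\]
Since $U''=-12$, every smooth function $\eta$ satisfies
\begin{equation}\label{entropy}
\Delta(\bar\psi(\eta))\,\Delta\eta=U\Big(\frac13(\Delta\eta)^2+\frac23|D^2\eta|^2\Big)+4|\nabla\eta|^4+\Div\mathbf G,
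\end{equation}
where
\[
\mathbf G=\frac13U'|\nabla\eta|^2\nabla\eta+\frac23U\big(\Delta\eta\,\nabla\eta-D^2\eta\,\nabla\eta\big).
\]
We apply this to $\eta_\eps$. Then $\Delta(\bar\psi(\eta_\eps))=(1-2\bar\psi(\eps))\omega$, and $\mathbf G=0$ on the walls.

The first term on the right of \eqref{entropy} is nonnegative, and part of it concentrates on the walls. Indeed, let $z_0\in\Gamma_0$, and let $n$ be the component of $z$ along the inner normal at $z_0$. Then $\eps^{-2}\psi(z_0+\eps z)\to3\alpha^2n^2$, and therefore
\[
\eps^{-1}\eta_\eps(z_0+\eps z)\to(1+\alpha^2n^2)^{1/2}\quad\text{in }C^2_{\rm loc}(\{n>0\}).
\]
By Fatou's lemma, the integral of that term over any short normal segment at $z_0$ has lower limit at least
\[
\int_0^\infty6\alpha^4(1+\alpha^2n^2)^{-5/2}dn=4\alpha^3 .
\]
The same holds on $\Gamma_1$. Use this in a thin neighbourhood of the walls and smooth convergence outside it, and then shrink the neighbourhood. We obtain
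\begin{equation}\label{visc}
\begin{aligned}
\lim_{\eps\to0}\int_\Omega\phi_\eps\Delta\omega\ge{}&\int_\Omega\chi\Big(\frac23U|D^2\eta|^2+4|\nabla\eta|^4\Big)+\int_{\partial\Omega}\chi\big(4\alpha^3-6\alpha^2|\nabla s|\big)\\
&+\int_\Omega\omega\big(2\chi'(\eta-s)_x+\chi''(\eta-s)-\chi\Delta s\big)-\chi'G_1 .
\end{aligned}
\end{equation}
The left side is finite by Step 2, so $\cD$ is locally integrable.

\emph{Step 4. Coercivity.} The mean of $\eta_y$ over a section is $1/w$. By the convexity of $|\cdot|^4$,
\[
\int_{h_0}^{h_1}\Big(\frac23U|D^2\eta|^2+4|\nabla\eta|^4\Big)dy\ge\frac4{w^3}+c\cD .
\]
On each wall, $4\alpha^3-6\alpha^2|\nabla s|\ge-2|\nabla s|^3$. For $x\notin[0,\ell]$ we have $|\nabla s|=1/w$, so the two walls exactly cancel the term $4/w^3$. Thus the first line on the right of \eqref{visc} is at least $c\int\chi\cD-C\int_0^\ell\chi$.

For the second line, \eqref{chain} and H\"older's inequality give
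\[
\int_{h_0}^{h_1}\big(|\omega|(1+|\nabla\eta|)+|\mathbf G|\big)dy\le C(1+\cD^{3/4}).
\]
The term containing $\chi\Delta s$ is supported in $0\le x\le\ell$, and Young's inequality absorbs it at the cost of $C\int_0^\ell\chi$. Inserting these bounds in \eqref{tested} proves \eqref{masterineq}.
\end{proof}

\subsection{Energy bounds and upstream behavior}

\begin{pro}\label{bounds}
Every forward flow satisfies
\begin{equation}\label{energy}
\sup_{X\in\mathbb R}\int_{\Omega_X}\big(u_1^3+|\bu|^2+\nu|\nabla\bu|^2\big)\le C,\qquad\int_{-\infty}^{-L}\cD\,dx\le C .
\end{equation}
\end{pro}

\begin{proof}
\emph{Step 1. Choice of weights.} Fix a function $\rho$ such that $\rho^{1/8}$ is smooth, $\rho=1$ on $(-\infty,-1]$, $\rho=0$ on $[2,\infty)$, and $\rho'<0$ in between. Then $|\rho'|+|\rho''|\le C\rho^{3/4}$. Fix also a smooth nonincreasing $\rho_*>0$ which equals $1$ for $x\le-1$, is constant for $x\ge\ell+1$, and satisfies $-\rho_*'\ge2C_0\rho_*$ on $[0,\ell]$. We use the weights
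\[
\chi(x)=\rho_*(x)\rho(x-X)\qquad\text{and}\qquad\chi(x)=\rho(3x/L+2).
\]
Both are nonincreasing and satisfy $|\chi'|\ge2C_0\chi$ on $[0,\ell]$. For both, Young's inequality bounds the second term on the right of \eqref{masterineq} by $\frac c2\nu\int\chi\cD+C\nu$.

\emph{Step 2. Removal of the upstream cutoff.} Apply \eqref{masterineq} to $\chi(x)\rho(-x-n)$. For a fixed flow $\cK$ is bounded, and it follows as $n\to\infty$ that $\int\chi\cD<\infty$. By \eqref{chain} and Lemma \ref{basic}, $\cK$ is at most a flow-dependent multiple of $\cD$. Hence the terms produced by differentiating $\rho(-x-n)$ have upper limit at most $C\nu$. After absorbing $\chi\cK$ and the terms with $\cK^{1/2}$, we arrive at
\[
\nu\int_{\mathbb R}\chi\cD+\int_{\mathbb R}|\chi'|\cK\le C\Big(\nu+\int_{\{\chi'\ne0\}}\frac{(\chi'')^2}{|\chi'|}+\int_0^\ell(\chi+|\chi'|)\Big).
\]

\emph{Step 3. Conclusion.} Since $-\chi'\ge0$, we have $(\chi'')^2\le2|\chi'|\sup|\chi'''|$. For the first weight the right side is at most $C$, while $\chi\ge c$ and $|\chi'|\ge c$ on $[X,X+1]$. With \eqref{chain} and \eqref{Kbounds}, this gives the first estimate. The second weight equals $1$ for $x\le-L$ and $0$ for $x\ge0$. For it the right side is at most $C(\nu+L^{-2})\le C\nu$, which gives the second estimate.
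\end{proof}

\begin{corollary}\label{cor}
Every forward flow satisfies
\begin{gather}
|\psi(z)-\psi(z')|\le C|z-z'|^{1/7}\quad\text{for }z,z'\in\mathbb R^2,\label{holder}\\
|\bu|+|\omega|+|\nabla\omega|\le C\nu^{-N}\quad\text{in }\Omega,\label{poly}\\
\int_0^1\Xi^2\,dy\le C\cD(x)\quad\text{for }x\le0 .\label{XiD}
\end{gather}
Moreover, for each fixed flow, $\Xi\to0$ uniformly in $y$ as $x\to-\infty$.
\end{corollary}

\begin{proof}
Consider a rectangle of width $r^7$ and height $r^5$, with $r\le1$. By \eqref{energy}, the means of $|\psi_x|$ and $|\psi_y|$ over it are at most $Cr^{-6}$ and $Cr^{-4}$. So the mean oscillation of $\psi$ is at most $Cr$. Summation over dyadic values of $r$ gives \eqref{holder}.

The bound \eqref{poly} follows from \eqref{energy} by finitely many applications of \eqref{stokes} and the Sobolev embedding. By \eqref{chain}, $\Xi=U\Delta\eta+U'(|\nabla\eta|^2-1)$, which gives \eqref{XiD}. Finally, $\Xi$ is Lipschitz and square integrable at the upstream end, so it tends to zero there.
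\end{proof}

\section{Analysis on the vorticity}\label{secvort}

\subsection{The vorticity away from the walls}
Fix $X\le L$. For $k\ge0$ define
\begin{multline*}
\cR_k=\big\{2^{-k-1}\delta\le\psi\le1-2^{-k-1}\delta\big\}\\
\cap\big\{X-(4+k)L\le x\le X+(1+k)L\big\}.
\end{multline*}

\begin{lemma}\label{enstrophy}
For small $\nu$,
\begin{equation}\label{Z0}
\int_{\cR_0}|\nabla\omega|^2\le\nu^{-3/4}.
\end{equation}
Moreover, there is $x_*\in[X-4L,X-3L]$ such that $|\Xi|\le\nu^{1/8}$ on $\cR_0\cap\{x=x_*\}$.
\end{lemma}

\begin{proof}
Put $Z_k=\int_{\cR_k}|\nabla\omega|^2$.

\emph{Step 1. The enstrophy inequality.} Choose a cutoff $\theta=\zeta(\psi)\chi(x)$ which equals $1$ on $\cR_k$ and is supported in $\cR_{k+1}$. We may arrange that $0\le\zeta,\chi\le1$, $|\zeta'|\le C_k/\delta$, $|\chi'|\le C/L$, and $\chi'\le0$ for $x\ge-L$. Multiply $\bu\cdot\nabla\Xi=\nu\Delta\omega$ by $\theta^2\Xi$ and integrate:
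\[
\int\theta^2|\nabla\omega|^2=\frac1\nu\int\zeta^2\chi\chi'u_1\Xi^2+\int\theta^2f'(\psi)\nabla\psi\cdot\nabla\omega-2\int\theta\,\Xi\,\nabla\theta\cdot\nabla\omega .
\]
The first integrand on the right is positive only where $x<-L$. By \eqref{energy} and \eqref{XiD}, the first term is therefore at most
\[
\frac C{\nu L}\Big(\int_{\cR_{k+1}}|\bu|^2\Xi^2\Big)^{1/2}\le CL+\int_{\cR_{k+1}}|\bu|^2\Xi^2 .
\]
Here we used $(\nu L)^{-2}=L$. Young's inequality and \eqref{energy} now give
\begin{equation}\label{Zk}
Z_k\le C_k\delta^{-2}\Big(L+\int_{\cR_{k+1}}(1+|\bu|^2)\omega^2\Big).
\end{equation}

\emph{Step 2. Interpolation.} On the unit disc, the Gagliardo--Nirenberg inequalities give
\[
\|\nabla v\|_{L^6}\le C\|v\|_{L^\infty}^{2/3}\|v\|_{H^3}^{1/3},\qquad\|D^2v\|_{L^3}\le C\|v\|_{L^\infty}^{1/3}\|v\|_{H^3}^{2/3}.
\]
Interior regularity gives $\|v\|_{H^3(B_1)}\le C(\|\nabla\Delta v\|_{L^2(B_2)}+\|v\|_{L^\infty(B_2)})$. Apply these to $v=\psi(z+r\,\cdot)-\psi(z)$, which is $O(r^{1/7})$ by \eqref{holder}. For $r\le1$ and $B_{2r}(z)\subset\Omega$ we get
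\[
\int_{B_r(z)}(1+|\bu|^2)\omega^2\le Cr^{2/7}\int_{B_{2r}(z)}|\nabla\omega|^2+Cr^{-4}.
\]
Take $r=\nu^{1/100}$. For fixed $k$ and small $\nu$, \eqref{holder} shows that the $2r$-neighbourhood of $\cR_{k+1}$ lies in $\cR_{k+2}$. Cover $\cR_{k+1}$ by at most $C_kLr^{-2}$ discs $B_r(z)$, $z\in\cR_{k+1}$, whose doubles have bounded overlap. Then \eqref{Zk} gives
\[
Z_k\le C_k\delta^{-2}\big(r^{2/7}Z_{k+2}+Lr^{-6}\big)\le\nu^{1/400}Z_{k+2}+L\nu^{-1/15}.
\]
Iterate this a fixed number $j\ge800N$ of times. By \eqref{poly}, $Z_{2j}\le CL\nu^{-2N}$. Hence $Z_0\le CL\nu^{-1/15}$, which implies \eqref{Z0}.

\emph{Step 3. A good section.} By \eqref{energy}, \eqref{Z0} and Chebyshev's inequality, there is $x_*\in[X-4L,X-3L]$ such that, with $S=\cR_0\cap\{x=x_*\}$,
\[
\cD(x_*)\le C\nu^{2/3},\qquad\int_S|\nabla\omega|^2dy\le C\nu^{-1/12}.
\]
The set $S$ is a segment, of length at least $c$ by \eqref{holder}. On it, $\|\Xi\|_{L^2}\le C\nu^{1/3}$ by \eqref{XiD}. Since $\Xi_y=\omega_y+12\eta_y$, also $\|\Xi_y\|_{L^2}\le C\nu^{-1/24}$. The one-dimensional Sobolev inequality gives $\sup_S\Xi^2\le C\nu^{7/24}\le\nu^{1/4}$.
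\end{proof}

\begin{pro}\label{core}
For every $\eps>0$ there is $\nu_0=\nu_0(\eps,\Omega)>0$ such that every forward flow with $\nu<\nu_0$ satisfies
\[
|\omega-f(\psi)|\le4\eps\quad\text{in }\{\delta\le\psi\le1-\delta,\ x\le L\}.
\]
\end{pro}

\begin{proof}
Let $z_0=(X,y_0)$ belong to this set, and put $t_0=\psi(z_0)$, $f_0=f(t_0)$. Suppose that $\omega(z_0)>f_0+4\eps$. The opposite case is treated in the same way, with $-\omega$ and $-f_0$ in place of $\omega$ and $f_0$.

Take $x_*$ from Lemma \ref{enstrophy}. The stream tube
\[
T=\{|\psi-t_0|\le\delta/2,\ x_*\le x\le X+L\}
\]
lies in $\cR_0$. Since $f$ is uniformly continuous, for small $\nu$ we have
\begin{equation}\label{inlet}
\omega<f_0+2\eps\quad\text{on }T\cap\{x=x_*\}.
\end{equation}
Let $\mathcal C$ be the component of $\{\omega>f_0+3\eps,\ x_*<x<X+L\}$ that contains $z_0$.

\emph{Step 1. The set $\mathcal C$ stays in $T$.} Otherwise $\mathcal C$ contains a simple arc $\gamma$ that crosses $\{\psi\in J\}$ from one side to the other, where $J$ is $(t_0,t_0+\delta/2)$ or $(t_0-\delta/2,t_0)$. By Lemma \ref{basic}, $\{\psi\in J\}$ is a topological strip, and $\gamma$ separates its two ends. Let $A\subset T$ be the part of this strip between $\{x=x_*\}$ and $\gamma$.

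Choose a smooth function $H$ with $H=0$ below $f_0+2\eps$ and $H=1$ above $f_0+3\eps$. On $\{\psi\in J\}$ define $\Theta=H(\omega)$ in $A$, $\Theta=0$ upstream of $A$, and $\Theta=1$ downstream of $A$. This function is smooth, by \eqref{inlet} and the choice of $\gamma$. Choose $\zeta\in C_c^\infty(J)$ with $\int\zeta=1$ and $|\zeta|+|\zeta'|\le C\delta^{-2}$. The field $\zeta(\psi)\bu$ is divergence free with flux $1$, and $\zeta(\psi)H'(\omega)$ vanishes near $\partial A$. Therefore
\begin{align*}
1=\int\zeta(\psi)\,\bu\cdot\nabla\Theta&=\nu\int_A\zeta(\psi)H'(\omega)\Delta\omega\\
&=-\nu\int_A\big(\zeta H''|\nabla\omega|^2+\zeta'H'\,\nabla\psi\cdot\nabla\omega\big).
\end{align*}
By \eqref{energy} and \eqref{Z0}, the right side is at most $C_\eps\delta^{-2}\nu^{1/4}$. This is impossible for small $\nu$.

\emph{Step 2. Decay from downstream.} Let $V=\omega-f_0-3\eps$ in $\mathcal C$ and $V=0$ elsewhere. By Step 1 and \eqref{inlet}, $V$ satisfies the hypotheses of Lemma \ref{decay} in $\{x<X+L\}$, with $g=0$. Hence
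\[
\int_{\{x<X+1\}}V^2\le C\nu^{-2N}e^{-cL}.
\]
On the other hand, $V(z_0)>\eps$ and $|\nabla V|\le C\nu^{-N}$. So this integral is at least $c_\eps\nu^{2N}$, a contradiction for small $\nu$.
\end{proof}

\subsection{The vorticity near the walls}

\begin{pro}\label{wall}
For small $\nu$, every forward flow satisfies, in $\Omega\cap\{x\le L/5\}$,
\begin{align}
\omega&\ge1&&\text{where }\delta\le\psi\le1/4,\label{lower1}\\
\omega&\ge\psi/\delta-\nu^2&&\text{where }\psi\le\delta .\label{lower2}
\end{align}
\end{pro}

\begin{proof}
Since $f>2$ on $[0,1/4]$, Proposition \ref{core} gives $\omega>1$ where $\delta\le\psi\le1/4$ and $x\le L$. This contains \eqref{lower1}. In $\Omega\cap\{x<L\}$ define
\[
V_1=(-\omega)_+\mathbf 1_{\{\psi<\delta\}},\qquad V_2=(\psi/\delta-\omega)_+\mathbf 1_{\{\psi<\delta\}}.
\]
These functions vanish near $\{\psi=\delta\}$, so they are Lipschitz. They vanish on the walls by Lemma \ref{basic}, and far upstream by the last statement of Corollary \ref{cor}. On their respective positivity sets,
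\[
\nu\Delta V_1-\bu\cdot\nabla V_1=0,\qquad\nu\Delta V_2-\bu\cdot\nabla V_2=\nu\omega/\delta\ge-\nu V_1/\delta .
\]
Apply Lemma \ref{decay} first to $V_1$ and then to $V_2$, and use \eqref{poly}. For small $\nu$,
\[
\int_{\{x<L/2\}}V_1^2+\int_{\{x<L/4\}}V_2^2\le e^{-cL}.
\]
Since $|\nabla V_2|\le C\delta^{-1}\nu^{-N}$, it follows that $V_2\le\nu^2$ for $x\le L/5$.
\end{proof}

\section{The inviscid limit and analysis on the stagnation points}\label{seclimit}

Throughout this section we assume that $\Omega$ carries forward flows for a sequence $\nu\to0$. We denote their stream functions and vorticities by $\psi_\nu$ and $\omega_\nu$. The aim is to show that $\Omega$ is the strip.

\subsection{The limit flow}
By \eqref{holder}, a subsequence of $\psi_\nu$ converges locally uniformly to a function $\psi\in C^{1/7}$. It satisfies $\psi=i$ on $\Gamma_i$ and is nondecreasing in $y$. By Proposition \ref{core} and interior elliptic estimates,
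\begin{equation}\label{euler}
\Delta\psi=f(\psi)\quad\text{in }\{0<\psi<1\},
\end{equation}
and $\psi_\nu\to\psi$ in $C^1_{\rm loc}$ in this set.

\begin{lemma}\label{strong}
For every $\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{weakeuler}
\int_\Omega\psi_x\psi_y(\phi_{xx}-\phi_{yy})+(\psi_y^2-\psi_x^2)\phi_{xy}=0 .
\end{equation}
\end{lemma}

\begin{proof}
For $0\le\xi\in C_c^\infty(\Omega)$ and $0<t\le1/4$, integration by parts gives
\[
\int\xi\omega_\nu(t-\psi_\nu)_+=\int_{\{\psi_\nu<t\}}\xi|\nabla\psi_\nu|^2-\int(t-\psi_\nu)_+\nabla\psi_\nu\cdot\nabla\xi .
\]
Take first $t=1/4$. By \eqref{energy} and Proposition \ref{wall}, we get $\int_{\{\psi_\nu<1/8\}}\xi|\omega_\nu|\le C_\xi$. For $t\le1/8$ the same identity then gives $\int_{\{\psi_\nu<t\}}\xi|\nabla\psi_\nu|^2\le C_\xi t$. By symmetry, this bound also holds on $\{\psi_\nu>1-t\}$. Together with the $C^1$ convergence in between, it shows that $\nabla\psi_\nu\to\nabla\psi$ strongly in $L^2_{\rm loc}(\Omega)$.

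By \eqref{vort} and \eqref{weak}, the integral in \eqref{weakeuler} formed with $\psi_\nu$ equals $\nu\int\psi_\nu\Delta^2\phi$. This tends to zero.
\end{proof}

\subsection{Absence of stagnation regions}
We use the usual nondegeneracy argument for the obstacle problem. If $O$ is a bounded open set, $v\in C(\overline O)$, $\Delta v\ge1$ in $O$ and $z\in O$, then the maximum principle gives
\begin{equation}\label{nondeg}
\max_{z'\in\partial O}\Big(v(z')-\frac14|z'-z|^2\Big)\ge v(z).
\end{equation}
We also use the weak Harnack inequality \cite[Theorem 8.18]{GT}. Let $\mathbb A$ be a bounded, uniformly elliptic matrix field, not necessarily symmetric. If $W\ge0$ and $\Div(\mathbb A\nabla W)\le0$ weakly in $B_{4r}$, then $r^{-2}\int_{B_{2r}}W\le C\inf_{B_r}W$, where $C$ depends only on the bounds for $\mathbb A$. The device of writing a drift in this form by means of its stream function is well known; see \cite{SSSZ}.

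\begin{pro}\label{nodead}
The sets $\{\psi=0\}$ and $\{\psi=1\}$ contain no disc of $\Omega$.
\end{pro}

\begin{proof}
By symmetry, it suffices to exclude that $\psi=0$ in a disc $B_{3r}\Subset\Omega$. The discs $B_r$ and $B_{2r}$ below are concentric with it. In this proof the constants may depend on $\psi$ and on the disc, but not on $\nu$.

\emph{Step 1. The stream function is very small.} Suppose that $\psi_\nu(z)>\delta$ at some $z\in B_{2r}$. By \eqref{lower1}, we can apply \eqref{nondeg} to $\psi_\nu-\delta$ in $\{\psi_\nu>\delta\}\cap B_r(z)$. This gives $\sup_{B_{3r}}\psi_\nu\ge r^2/4$, which is false for small $\nu$.

Thus $\psi_\nu\le\delta$ in $B_{2r}$. By \eqref{lower2}, $v=\psi_\nu-\delta\nu^2$ satisfies $\Delta v\ge v/\delta$ there. On a square of side $r$ centred at $(x_0,y_0)\in B_r$, compare $v$ with a multiple of
\[
\cosh\frac{x-x_0}{\sqrt\delta}+\cosh\frac{y-y_0}{\sqrt\delta}.
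\]
Since $\delta^{-1/2}=|\log\nu|^2$, we obtain for small $\nu$
\begin{equation}\label{tiny}
0\le\psi_\nu\le\delta\nu^2+Ce^{-c|\log\nu|^2}<\nu\quad\text{in }B_r .
\end{equation}

\emph{Step 2. The vorticity is not small.} In $\{\psi_\nu<\nu\}$, equation \eqref{vort} reads $\Div(\mathbb A\nabla\omega_\nu)=0$, where
\[
\mathbb A=\begin{pmatrix}1&\beta\\-\beta&1\end{pmatrix},\qquad\beta=\min(\psi_\nu/\nu,1).
\]
This matrix is bounded and elliptic in all of $\Omega$, uniformly in $\nu$. In $\Omega\cap\{x<L/5\}$ set
\[
W=\begin{cases}\min\big(\omega_\nu+\nu^2,\ \nu/(2\delta)\big)&\text{where }\psi_\nu<\nu,\\ \nu/(2\delta)&\text{elsewhere.}\end{cases}
\]
By \eqref{lower2}, $W\ge0$, and $W$ is constant near $\{\psi_\nu=\nu\}$. Hence $\Div(\mathbb A\nabla W)\le0$.

For small $\nu$ we have $W=\nu/(2\delta)$ on a fixed disc compactly contained in $\{0<\psi<1\}$. Join this disc to $B_r$ by a fixed chain of discs in $\Omega$. The weak Harnack inequality gives $W\ge c\nu/\delta$ in $B_r$. By \eqref{tiny}, therefore, $\omega_\nu\ge c\nu/\delta-\nu^2$ in $B_r$.

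Take $0\le\xi\in C_c^\infty(B_r)$ with $\int\xi=1$. Using \eqref{tiny} again,
\[
c\nu/\delta-\nu^2\le\int\omega_\nu\xi=\int\psi_\nu\Delta\xi\le C\nu .
\]
This is impossible, because $\delta\to0$.
\end{proof}

It remains to exclude vertical slits. As in the proof that the free boundary is continuous in \cite[Section 5.3]{LLSX}, we use that monotonicity in $y$ produces a nonnegative superharmonic function.

\begin{pro}\label{noslit}
We have $0<\psi<1$ in $\Omega$.
\end{pro}

\begin{proof}
By symmetry, it suffices to show that $E=\{\psi=0\}\cap\Omega$ is empty. Suppose it is not. By monotonicity, $E$ is a union of vertical segments standing on $\Gamma_0$. Translate the coordinates so that the top of one maximal segment is the origin. The origin then lies in $\Omega$.

\emph{Step 1. The segment is isolated.} Suppose that there are points $(x_j,y_j)\in E$ tending to the origin, with $x_j\ne0$. Fix a small $d>0$. Let $R_j\subset\Omega$ be the rectangle in which $x$ lies between $0$ and $x_j$, and $-4d<y<-d$. For large $j$, $\psi$ vanishes on its vertical sides, so $\psi\le C|x_j|^{1/7}$ in $R_j$.

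By Proposition \ref{nodead}, $\psi(z)>0$ at some point $z\in R_j$ with $-3d<y<-2d$. By \eqref{euler}, we may apply \eqref{nondeg} in $\{\psi>0\}\cap R_j$. The maximum must be attained on a horizontal side, so $\sup_{R_j}\psi\ge d^2/4$. This is false for large $j$. Hence $E$ coincides with $\{x=0,\ y\le0\}$ near the origin.

\emph{Step 2. Expansion at the tip.} The map $\zeta=\sqrt{y+ix}$ takes a small slit disc onto a half disc in $\{\re\zeta>0\}$. As a function of $\zeta$, $\psi$ vanishes on the diameter, and its Laplacian is $4|\zeta|^2f(\psi)$. Its odd extension is therefore $C^1$ and has Laplacian $O(|\zeta|^2)$. Expanding the Newtonian potential, we get
\begin{equation}\label{tip}
\psi=a_1\re\zeta+a_2\im\zeta^2+a_3\re\zeta^3+O(|\zeta|^{7/2}).
\end{equation}

\emph{Step 3. The coefficient $a_1$ vanishes.} By the $C^1$ regularity in $\zeta$, the functions $r^{-1/2}\psi(r\,\cdot)$ converge in $H^1_{\rm loc}(\mathbb R^2)$ to $\psi^0=a_1\re\sqrt{y+ix}$ as $r\to0$. So $\psi^0$ satisfies \eqref{weakeuler} in the plane. For this function,
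\[
\sigma=(\psi^0_y)^2-(\psi^0_x)^2=\frac{a_1^2\,y}{4(x^2+y^2)},\qquad\tau=\psi^0_x\psi^0_y=\frac{a_1^2\,x}{8(x^2+y^2)}.
\]
In the sense of distributions, $\frac12\sigma_x-\tau_y=0$, while $\tau_x+\frac12\sigma_y$ is a point mass of size $\pi a_1^2/4$ at the origin. Thus \eqref{weakeuler} says that $a_1^2\phi_x(0)=0$ for every $\phi$, and $a_1=0$.

\emph{Step 4. The contradiction.} Both $\im\zeta^2$ and $\re\zeta^3$ change sign in the half disc. Since $\psi\ge0$, \eqref{tip} gives $a_2=0$ and then $a_3=0$. Hence $\psi(0,y)=O(y^{7/4})$ as $y\downarrow0$.

In the slit disc, $\psi_y$ is nonnegative, is not identically zero, and satisfies $\Delta\psi_y=f'(\psi)\psi_y\le0$. It is thus a positive superharmonic function of $\zeta$ in the half disc. Hopf's barrier gives $\psi_y\ge c\zeta$ for small real $\zeta>0$. Therefore $\psi(0,y)\ge cy^{3/2}$, which contradicts the upper bound.
\end{proof}

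\subsection{Rigidity of the nozzle}

\begin{pro}\label{rigid}
Let $\Omega$ be a nozzle. Suppose that $\psi\in C(\overline\Omega)\cap C^2(\Omega)$ satisfies $\psi=i$ on $\Gamma_i$ and
\[
0<\psi<1,\qquad\psi_y\ge0,\qquad\Delta\psi=f(\psi)\qquad\text{in }\Omega .
\]
Then $\Omega=\mathbb R\times(0,1)$.
\end{pro}

\begin{proof}
By elliptic regularity, $\psi$ is uniformly $C^{1,1/2}$ in $\overline\Omega$ and analytic in $\Omega$. Put $\eta=\kappa(\psi)$ and $P=|\nabla\psi|^2-U(\eta)^2$.

\emph{Step 1. A lower bound for the gradient.} Suppose that $\inf P=-m<0$. Translate a minimizing sequence horizontally, if necessary, and pass to the limit. We obtain a solution with $\psi_y\ge0$ and the same boundary values, in $\Omega$ or in a strip, for which $P$ attains its minimum $-m$. At the minimum point $U^2\ge m$, so $0<\psi<1$ there. Let $O$ be the component of $\{0<\psi<1\}$ that contains this point.

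The set $O$ contains a vertical segment on which $\psi$ increases from $0$ to $1$. The strong maximum principle for $\Delta\psi_y=f'(\psi)\psi_y$ thus gives $\psi_y>0$ in $O$. Let $\vartheta=\arctan(\psi_x/\psi_y)$. Since $\nabla(U^2)=2f(\psi)\nabla\psi$, we find
\[
\nabla P=2(D^2\psi\,\nabla\psi-\Delta\psi\,\nabla\psi)=2|\nabla\psi|^2(\vartheta_y,-\vartheta_x).
\]
This is the classical relation between the pressure and the flow angle, which is also the starting point of \cite{GXX1}. It gives $\Div(|\nabla\psi|^{-2}\nabla P)=0$ in $O$. By the strong maximum principle, $P\equiv-m$ in $O$. But $P\ge-U^2$, and $U\to0$ at $\partial O$. This contradiction shows that $P\ge0$, that is,
\[
|\nabla\eta|\ge1\quad\text{in }\Omega .
\]

\emph{Step 2. Identification of the nozzle.} Take $(x,y)\in\Omega$ with $x<-1$, and follow the curve of steepest descent of $\eta$ from this point at unit speed. Along it, $\eta$ decreases at rate at least $1$. So the curve reaches $\Gamma_0$ within length $\eta(x,y)<1$, and it stays in $\{x<0\}$. Hence $y\le\eta(x,y)$. The curve of steepest ascent gives $1-y\le1-\eta(x,y)$.

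Thus $\eta=y$ for $x<-1$. By analyticity, $\eta=y$ throughout $\Omega$. The boundary values now give $h_0\equiv0$ and $h_1\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If no $R_*$ exists, then $\Omega$ carries forward flows for a sequence $\nu\to0$. By \eqref{euler} and Proposition \ref{noslit}, a subsequential limit of their stream functions satisfies the hypotheses of Proposition \ref{rigid}. Hence $\Omega=\mathbb R\times(0,1)$, which was excluded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amick} C. J. Amick, Steady solutions of the Navier--Stokes equations in unbounded channels and pipes, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) \textbf{4} (1977), 473--513.

\bibitem{Amick2} C. J. Amick, On Leray's problem of steady Navier--Stokes flow past a body in the plane, \emph{Acta Math.} \textbf{161} (1988), 71--130.

\bibitem{BF} F. Bernis and A. Friedman, Higher order nonlinear degenerate parabolic equations, \emph{J. Differential Equations} \textbf{83} (1990), 179--206.

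\bibitem{DM} A.-L. Dalibard and N. Masmoudi, Separation for the stationary Prandtl equation, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{130} (2019), 187--297.

\bibitem{DGG} R. Dal Passo, H. Garcke and G. Gr\"un, On a fourth-order degenerate parabolic equation: global entropy estimates, existence, and qualitative behavior of solutions, \emph{SIAM J. Math. Anal.} \textbf{29} (1998), 321--342.

\bibitem{Fraenkel} L. E. Fraenkel, On a theory of laminar flow in channels of a certain class, \emph{Proc. Cambridge Philos. Soc.} \textbf{73} (1973), 361--390.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{GGKRS} G. P. Galdi, F. Gazzola, M. V. Korobkov, X. Ren and G. Sperone, On the uniqueness and structural stability of Couette--Poiseuille flow in a channel for arbitrary values of the flux, arXiv:2602.16460.

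\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{GW} D. Gilbarg and H. F. Weinberger, Asymptotic properties of steady plane solutions of the Navier--Stokes equations with bounded Dirichlet integral, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) \textbf{5} (1978), 381--404.

\bibitem{Goldstein} S. Goldstein, On laminar boundary-layer flow near a position of separation, \emph{Quart. J. Mech. Appl. Math.} \textbf{1} (1948), 43--69.

\bibitem{GXX1} C. Gui, C. Xie and H. Xu, On a classification of steady solutions to two-dimensional Euler equations, arXiv:2405.15327.

\bibitem{GXX2} C. Gui, C. Xie and H. Xu, A selection principle for 2D steady Euler flows via the vanishing viscosity limit, arXiv:2601.08647.

\bibitem{HN} F. Hamel and N. Nadirashvili, Shear flows of an ideal fluid and elliptic equations in unbounded domains, \emph{Comm. Pure Appl. Math.} \textbf{70} (2017), 590--608.

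\bibitem{Kang} K. Kang, On regularity of stationary Stokes and Navier--Stokes equations near boundary, \emph{J. Math. Fluid Mech.} \textbf{6} (2004), 78--101.

\bibitem{LS} O. A. Ladyzhenskaya and V. A. Solonnikov, Determination of solutions of boundary value problems for stationary Stokes and Navier--Stokes equations having an unbounded Dirichlet integral, \emph{Zap. Nauchn. Sem. LOMI} \textbf{96} (1980), 117--160.

\bibitem{LLSX} C. Li, Y. L\"u, H. Shahgholian and C. Xie, Analysis on the steady Euler flows with stagnation points in an infinitely long nozzle, arXiv:2203.08375.

\bibitem{Modica} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} \textbf{38} (1985), 679--684.

\bibitem{Moffatt} H. K. Moffatt, Viscous and resistive eddies near a sharp corner, \emph{J. Fluid Mech.} \textbf{18} (1964), 1--18.

\bibitem{SSSZ} G. Seregin, L. Silvestre, V. \v Sver\'ak and A. Zlato\v s, On divergence-free drifts, \emph{J. Differential Equations} \textbf{252} (2012), 505--540.

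\bibitem{SWX} K. Sha, Y. Wang and C. Xie, Rigidity of Hagen--Poiseuille flows in a straight pipe, arXiv:2612.01767.

\bibitem{SWZ} W. Shen, Y. Wang and Z. Zhang, Boundary layer separation and local behavior for the steady Prandtl equation, \emph{Adv. Math.} \textbf{389} (2021), 107896.

\bibitem{Smith1} F. T. Smith, Upstream interactions in channel flows, \emph{J. Fluid Mech.} \textbf{79} (1977), 631--655.

\bibitem{Smith2} F. T. Smith, The separating flow through a severely constricted symmetric tube, \emph{J. Fluid Mech.} \textbf{90} (1979), 725--754.

\end{thebibliography}

\end{document}
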